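\documentclass[11pt]{amsart}

\usepackage{amsthm, amsfonts, amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{cor}[dfn]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[dfn]{Remark}

\newcommand{\z}{\mathbb{Z}}
\newcommand{\q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ppp}{\mathfrak{p}}
\newcommand{\pb}{\overline{\mathfrak{p}}}
\newcommand{\Hb}{\overline{H}}
\newcommand{\Ht}{\tilde{H}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\tors}{\mathrm{Tor}_1^{\z}}
\newcommand{\fff}{{F^\times}}
\newcommand{\rr}{{R^\times}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\arr}{\rightarrow}
\newcommand{\se}{\subseteq}
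\newcommand{\diag}{\mathrm{diag}}
\newcommand{\im}{\mathrm{im}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\chr}{\mathrm{char}}
\newcommand{\mtx}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title{An integral Bloch-Wigner theorem and a question of Suslin}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

The theorem of Bloch and Wigner describes the third homology of $\SL_2$ over
an algebraically closed field of characteristic zero in terms of the Bloch
group. For an arbitrary infinite field $F$, Suslin
\cite[Theorem 5.2]{suslin1991} established the exact sequence
\begin{equation}\label{suslin}
0 \arr \tors(\mu_F,\mu_F)^\sim \arr K_3(F)^\ind \arr B(F) \arr 0,
\end{equation}
whose first term is an extension of $\tors(\mu_F,\mu_F)$ by a group of order
at most two. The group $\SL_2$ no longer occurs here, and Suslin asked whether
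the natural map
\[
\alpha: H_3(\SL_2(F),\z)_\fff \arr K_3(F)^\ind
\]
is an isomorphism \cite[Question 4.4]{sah1989}.

Mirzaii \cite[Theorem 5.1]{mirzaii2011} gave a Bloch-Wigner sequence over
rings $R$ with many units, with middle term
\[
\Ht_3(\SL_2(R),\z)=H_3(\GL_2(R),\z)/
\im\big(H_3(\rr,\z)\oplus \rr\otimes H_2(\rr,\z)\big).
\]
He expressed this term through the homology of $\SL_2$ after inverting $2$,
or when all units are squares \cite[Corollary 5.4]{mirzaii2011}. Later
(\ref{suslin}) was extended to large classes of rings
\cite{mirzaii-mokari}, \cite{mirzaii2017}, but for $\SL_2$ the prime $2$
remained an obstacle even over fields. Hutchinson's refined Bloch-Wigner
complex is known to be exact up to $4$-torsion \cite{hutchinson-bw}.
Hutchinson and Tao proved that $\alpha$ is surjective \cite{hutchinson-tao},
and Mirzaii \cite{mirzaii2015} showed that it is bijective if and only if both
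maps
\[
H_3(\SL_2(F),\z)_\fff \arr H_3(\GL_2(F),\z) \arr H_3(\GL_3(F),\z)
\]
are injective. They are injective after inverting $2$, and also when $F$ is
quadratically closed or $F=\mathbb{R}$ \cite{mirzaii2008}. The injectivity of
the second map is the first nontrivial case of Suslin's injectivity problem for
$H_n(\GL_{n-1}(F))\arr H_n(\GL_n(F))$ \cite[Problem 4.13]{sah1989}. That
problem is solved in \cite[Theorem 9.18]{gkrw} for coefficient fields in which
$(n-1)!$ is invertible.

In this article we settle the integral question for both maps. We prove that
\[
H_3(\GL_2(F),\z) \arr H_3(\GL_3(F),\z)
\]
is injective for every infinite field $F$. We deduce that the image
$\Hb_3(\SL_2(F),\z)$ of $H_3(\SL_2(F),\z)$ in $H_3(\GL_2(F),\z)$ is isomorphic
to $K_3(F)^\ind$ and to Mirzaii's group. This gives the Bloch-Wigner exact
sequence
\[
0 \arr \tors(\mu_F,\mu_F)^\sim \arr \Hb_3(\SL_2(F),\z) \arr B(F) \arr 0,
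\]
with no prime inverted and no condition on squares (Theorem \ref{main}).

The image cannot be replaced by the coinvariants: the answer to Suslin's
question is negative, already for $F=\q$. If $F$ is infinite and finitely
generated, then $\alpha$ is bijective when $F$ is a global field of
characteristic $2$, and has infinite kernel in all other cases. If $F$ is
finitely generated over an algebraically closed field, then $\alpha$ is
bijective exactly when the transcendence degree is at most one
(Theorem \ref{question}).

Our results concern fields. The isomorphism with $K_3^\ind$ fails for some
rings with many units (Remark \ref{rings}). We identify $\ker(\alpha)$ with
the image of a differential, but we have no closed formula for it.

The proof starts from Mirzaii's description of the kernel of the
stabilization map by relations among the Steinberg relations
\cite{mirzaii2012}. Our main task is to find generators for these relations
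modulo two (Proposition \ref{syzygy}). We deform a relation to zero over the
affine line, using the semilocal simplices of Suslin and Voevodsky
\cite{suslin-voevodsky}, \cite{suslin2003} and the Milnor conjecture. We then
show that its class does not change along the line. This second step is
modelled on Rudenko's homotopy invariance theorem, which has rational
coefficients \cite{rudenko}.

\subsection*{Notation}
Throughout, $F$ is an infinite field, $\GL_n=\GL_n(F)$ and $\SL_n=\SL_n(F)$.
Homology has integral coefficients unless others are shown. We put
$G_R=\rr/(\rr)^2$ and $k_n^M(R)=K_n^M(R)/2$. A unit and its class in $G_R$ are
denoted by the same letter, so $-a$ is the product of the classes of $-1$ and
$a$. The subgroup of an abelian group $A$ killed by $2$ is ${}_2A$.

\section{Bloch groups modulo two}

Let $R$ be a semilocal ring with infinite residue fields. The pre-Bloch group
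$\ppp(R)$ has generators $[a]$, where $a,1-a\in\rr$, and relations
\begin{equation}\label{five}
[a]-[b]+\bigg[\frac ba\bigg]-\bigg[\frac{1-a^{-1}}{1-b^{-1}}\bigg]
+\bigg[\frac{1-a}{1-b}\bigg]=0, \qquad a-b\in\rr.
\end{equation}
Let $(\rr\otimes\rr)_\sigma$ be the quotient of $\rr\otimes\rr$ by the
elements $a\otimes b+b\otimes a$. The map
$\lambda:\ppp(R)\arr(\rr\otimes\rr)_\sigma$, $[a]\mapsto a\otimes(1-a)$, has
cokernel $K_2^M(R)$, and its kernel is the Bloch group $B(R)$
\cite[\S 1]{mirzaii2011}.

\begin{dfn}
Let $\pb(R)$ be the quotient of $\ppp(R)/2$ by the elements $[a]+[a^{-1}]$ and
$[a]+[1-a]$. For a subspace $V\se G_R$ containing $-1$, let
\[
S(V)=(V\otimes V)/\lan (-v)\otimes v: v\in V\ran.
\]
We write $v\circ v'$ for the class of $v\otimes v'$, and put
$s(a)=a\circ(1-a)$.
\end{dfn}

The product $\circ$ is commutative, because
\begin{equation}\label{polar}
v\otimes v'+v'\otimes v=(-vv')\otimes vv'+(-v)\otimes v+(-v')\otimes v'.
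\end{equation}
A retraction $G_R\arr V$ shows that $S(V)\se S(G_R)$. Since
$\lambda([a]+[a^{-1}])=a\otimes(-a)$, we have an exact sequence
\begin{equation}\label{weight2}
\pb(R)\overset{s}{\arr} S(G_R)\arr k_2^M(R)\arr 0.
\end{equation}
We shall prove that $s$ is injective over a field.

We need some motivic cohomology. Let $R$ be the semilocal ring of finitely
many points on a smooth connected $F$-variety. Its motivic cohomology groups
$H^{p,n}(R)$ with coefficients $\z/2$ are computed by the complex of sections
$\z/2(n)(R)$ \cite[\S 4]{voevodsky2000}. They have the following properties.
\begin{itemize}
\item[(M1)] $H^{p,n}(R)=0$ for $p>n$, and $H^{n,n}(R)\simeq k_n^M(R)$
naturally \cite{elbaz-muller}, \cite{kerz}.
\item[(M2)] Let $p<n$. If $\chr(F)\neq2$, multiplication by the generator
$\tau$ of $H^{0,1}(F)$ is an isomorphism $H^{p,n-1}(R)\arr H^{p,n}(R)$
\cite{voevodsky2003}. If $\chr(F)=2$, then $H^{p,n}(R)=0$
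\cite{geisser-levine}.
\end{itemize}
The Bockstein map $H^{n-1,n}(F)\arr K_n^M(F)$ has image ${}_2K_n^M(F)$ and
sends $\tau\xi$ to $\{-1\}\xi$. This gives the well known equality
\begin{equation}\label{torsion}
{}_2K_n^M(F)=\{-1\}\cdot K_{n-1}^M(F),
\end{equation}
which for $n=2$ is due to Suslin \cite{suslin1987}.

Let $\OO_m$ be the semilocal ring of the algebraic $m$-simplex over $F$ at its
vertices. These rings form a simplicial ring $\OO_\bullet$. We have $\OO_0=F$,
and $\OO_1\se F(t)$ consists of the functions regular at $0$ and $1$. For a
functor $X$ with values in abelian groups, put $\pi_iX=\pi_i(X(\OO_\bullet))$.
Thus $\pi_0X=0$ means that every element of $X(F)$ equals $y(1)-y(0)$ for some
$y\in X(\OO_1)$. For example $\pi_0G=0$, since the unit $1-t+ta$ joins $1$ to
$a$. If $X$ and $Y$ take values in $\F_2$-vector spaces, the Eilenberg-Zilber
theorem gives
\begin{equation}\label{kunneth}
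\pi_0X=\pi_0Y=0 \ \Longrightarrow\ \pi_0(X\otimes Y)=\pi_1(X\otimes Y)=0.
\end{equation}

\begin{lem}\label{deform}
Let $n\geq2$.
\par {\rm (i)} $\pi_ik_n^M=0$ for all $i$.
\par {\rm (ii)} Let $0\arr Z\arr X\arr Y\arr k_n^M\arr0$ be a sequence of
functors which is exact on every $\OO_m$. If $\pi_0X=\pi_1Y=0$, then
$\pi_0Z=0$.
\end{lem}
\begin{proof}
(i) For $r\geq1$ the terms of the motivic complex $\z(r)$ are rationally
contractible presheaves, so the total complex of $\z(r)(\OO_\bullet)$ is
acyclic \cite[\S 2]{suslin2003}. The same then holds for $\z/2(r)$. Let $C$ be
the cone of $\tau:\z/2(n-1)\arr\z/2(n)$ if $\chr(F)\neq2$, and let $C=\z/2(n)$
otherwise. The total complex of $C(\OO_\bullet)$ is acyclic. By (M1) and (M2),
the only cohomology of $C(\OO_m)$ is $k_n^M(\OO_m)$, in degree $n$. Hence
$k_n^M(\OO_\bullet)$ is acyclic.

(ii) Use the exact sequences $\pi_2k_n^M\arr\pi_1(X/Z)\arr\pi_1Y$ and
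$\pi_1(X/Z)\arr\pi_0Z\arr\pi_0X$.
\end{proof}

\begin{prp}\label{bloch2}
For every infinite field $F$, the map $s:\pb(F)\arr S(G_F)$ is injective.
\end{prp}
\begin{proof}
Let $Z(R)$ be the kernel of $s$ on $\pb(R)$. We first show that
$B(K)\arr Z(K)$ is surjective for every infinite field $K$. Let $x\in\ppp(K)$
represent an element of $Z(K)$. After changing $x$ by elements
$[a]+[a^{-1}]$, we have $\lambda(x)=2\xi$ for some $\xi$. By (\ref{torsion}),
$\xi=(-1)\otimes b+\lambda(x')$ for some $b$ and $x'$. Then $x-2x'\in B(K)$,
as required.

The maps $K_3^M(F)\arr K_3^M(F(t))$ and $K_3(F)\arr K_3(F(t))$ have the same
cokernel, by the localization sequences. So (\ref{suslin}) shows that
$B(F)\arr B(F(t))$ is surjective. Hence $Z(F)\arr Z(F(t))$ is surjective.

For $e\in F$ there is a homomorphism $\pb(F(t))\arr\pb(F)$ given by
$[f]\mapsto[f(e)]$, where $[0]=[1]=[\infty]=0$. Indeed, the terms of
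(\ref{five}) are the cross-ratios of the four-element subsets of a set of five
points, and in $\pb$ the order of the points is irrelevant. If some term has a
nondegenerate specialization, choose a coordinate in which its four points
have distinct specializations. If the fifth point stays distinct from them, we
get a relation (\ref{five}) over $F$. Otherwise three terms vanish and the
other two are equal.

These homomorphisms are the identity on $\pb(F)$. It follows that $y(0)=y(1)$
for every $y\in Z(\OO_1)$, and it remains to prove $\pi_0Z=0$. We apply
Lemma \ref{deform} to (\ref{weight2}). The elements $[(1-t)a+tb]$ show that
all generators have the same class in $\pi_0\pb$, and (\ref{five}) shows that
this class is zero. The kernel of $G\otimes G\arr S(G)$ has trivial $\pi_0$,
as one sees by joining $v$ to $1$ in $(-v)\otimes v$. Therefore $\pi_1S(G)=0$
by (\ref{kunneth}).
\end{proof}

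\section{Relations among the Steinberg relations}

\begin{dfn}
Let $D(F)$ be the quotient of $G_F^{\otimes3}$ by the following relations,
where $\lan a,b,c\ran$ is the class of $a\otimes b\otimes c$:
\begin{itemize}
\item[(D1)] $\lan a,a,c\ran=0$;
\item[(D2)] $\lan a,b,c\ran+\lan b,c,a\ran+\lan c,a,b\ran=0$;
\item[(D3)] $\lan -a,1-a,a\ran=0$ for $a\in F\setminus\{0,1\}$.
\end{itemize}
\end{dfn}

By (D1), $\lan a,b,c\ran=\lan b,a,c\ran$. The map
\begin{equation}\label{rho}
\rho: a\otimes b\otimes c\mapsto a\otimes\{b,c\}+b\otimes\{a,c\}
\end{equation}
from $G_F^{\otimes3}$ to $G_F\otimes k_2^M(F)$ respects the three relations.

\begin{prp}\label{syzygy}
For every infinite field $F$, the map $\rho:D(F)\arr G_F\otimes k_2^M(F)$ is
injective.
\end{prp}

The proof occupies Sections \ref{rational} and \ref{proof}.

\begin{rem}
Up to signs, (D3) corresponds to the boundary $[a]\otimes a$ of a trilogarithm
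in Goncharov's complex of weight three \cite{goncharov}. So the proposition
is a counterpart modulo two of his conjecture on the second cohomology of that
complex. With rational coefficients and in characteristic zero, this
cohomology was computed by Bolbachan \cite{bolbachan}.
\end{rem}

\begin{lem}\label{special}
For $e\in F$, let $\sigma_e:F(t)^\times\arr\fff$ send a function to the
leading coefficient of its expansion in $t-e$. Then $\sigma_e$ induces a
homomorphism $D(F(t))\arr D(F)$.
\end{lem}
\begin{proof}
Only (D3) needs checking. If $a$ and $1-a$ are units at $e$, it goes to a
relation (D3). If one of them vanishes at $e$, the other is sent to $1$. If
$a$ has a pole, then $\sigma_e(1-a)=\sigma_e(-a)$ and (D1) applies.
\end{proof}

\section{The rational function field}\label{rational}

We study $K=F(t)$ through Milnor's filtration by degree \cite{milnor}. Its
use for relations of weight three is due to Rudenko \cite{rudenko}. So is the
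idea of comparing the group $U^1$ below with the square of an augmentation
ideal. We give all the arguments, since we cannot neglect torsion.

Well-order the monic irreducible polynomials so that those of smaller degree
come first. Fix one of them, $P$, of degree $d$, and put $L=F[t]/(P)$. Let
$U\se K^\times$ be generated by $\fff$ and the polynomials $P'<P$. It contains
every nonzero polynomial of degree less than $d$. So the reduction
$U\arr L^\times$, $f\mapsto\bar f$, is surjective. Let $U^1$ be its kernel, and
let
\[
W\se V\se V'\se G_K
\]
be the images of $U^1$, $U$ and $U\cdot P^\z$. Then $V/W=G_L$ and
$V'=V\oplus\F_2P$.

We call $w\in U^1$ \emph{good} if $1-w\in PU$. Division by $P$ gives:
\begin{itemize}
\item[($*$)] A nonzero multiple of $P$ of degree less than $2d$ lies in $PU$.
In particular, if $A,B\in U$ are polynomials of degree less than $2d$ and
$A\equiv B \pmod P$, then $A/B$ is good or equal to $1$.
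\end{itemize}

The \emph{height} of a rational function is the larger of the degrees of its
numerator and denominator, in lowest terms. Put $i=\lfloor d/2\rfloor$ and
$j=\lfloor(d-1)/2\rfloor$, so that $i+j=d-1$. Every $x\in L^\times$ has a lift
\begin{equation}\label{thue}
\tilde x=A/B\in U,\qquad \deg A\leq i,\quad \deg B\leq j.
\end{equation}
This is Thue's lemma: the linear map $(A,B)\mapsto\bar A-x\bar B$ goes from a
space of dimension $d+1$ to one of dimension $d$. We fix such lifts.

\begin{lem}\label{generators}
The group $U^1$ is generated by good elements of height at most $d+j$.
\end{lem}
\begin{proof}
Let $U'\se U^1$ be generated by the elements
$\tilde x\tilde y/\widetilde{xy}$ and $c/\tilde{\bar c}$, where
$x,y\in L^\times$ and $c$ is a nonzero constant or a polynomial $P'<P$. Then
$x\mapsto\tilde x$ is a surjective homomorphism $L^\times\arr U/U'$ and a
section of the reduction. Hence $U'=U^1$. The listed elements have height at
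most $d+j<2d$, so those different from $1$ are good.
\end{proof}

\begin{lem}\label{steinberg}
Let $N\se S(V')$ be spanned by the elements $s(w)$ with $w$ good. If
$\xi\in V'\otimes W$ has trivial image in $k_2^M(K)$, then its image in
$S(V')$ lies in $N$.
\end{lem}
\begin{proof}
Let $J$ be the kernel of $S(V')\arr k_2^M(K)$. Call $f$ \emph{admissible} if
$f,1-f\in U$ and $f$ has height at most $d+j$.

We claim that $J/N$ is spanned by the $s(f)$ with $f$ admissible. Since
$P\circ P=P\circ(-1)$, an element of $J$ has the form $\eta+P\circ v$ with
$\eta\in S(V)$ and $v\in V$. The tame symbol at $P$ shows that $v\in W$. For
good $w$ we have $s(w)\equiv P\circ w$ modulo $S(V)$. So by
Lemma \ref{generators} we can subtract an element of $N$ and arrive in $S(V)$.
Repeat this with the largest polynomial $P'<P$ which still occurs. The
generators given by Lemma \ref{generators} for $P'$ are admissible for $P$.
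After finitely many steps we arrive in $S(G_F)$. As $k_2^M(F)\arr k_2^M(K)$ is
injective, what is left is a sum of elements $s(a)$ with $a\in F$. This proves
the claim.

If $z$ is one of the last three arguments in (\ref{five}), then $1-z$ is,
respectively,
\begin{equation}\label{oneminus}
\frac{a-b}{a},\qquad \frac{a-b}{a(1-b)},\qquad \frac{a-b}{1-b}.
\end{equation}
Let $f$ be admissible and $x=\bar f$. The lift $\tilde x$ is admissible too.
Suppose $f\neq\tilde x$. The numerator of $f-\tilde x$ has degree at most
$d+j+i=2d-1$, so $f-\tilde x\in PU$ by ($*$). For $a=f$ and $b=\tilde x$, the
last three arguments in (\ref{five}) are therefore good. Hence in all cases
\begin{equation}\label{lift}
s(f)\equiv s(\tilde x)\pmod N.
\end{equation}

Now let $x\neq y$ in $L\setminus\{0,1\}$, and take $a=\tilde x$, $b=\tilde y$.
The numerator of $a-b$ has degree at most $i+j<d$, so $a-b\in U$. The five
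arguments in (\ref{five}) have height at most $2i\leq d$, so they are
admissible by (\ref{oneminus}). So are $1-\tilde x$ and $\tilde x^{-1}$. By
(\ref{lift}) and the claim, we obtain a surjective homomorphism
\[
\gamma:\pb(L)\arr J/N,\qquad [x]\mapsto s(\tilde x).
\]

Extend the reduction to $V'\arr G_L$ by $P\mapsto1$. The induced map
$S(V')\arr S(G_L)$ kills the image of $V'\otimes W$, and in particular it
kills $N$. The composite of $\gamma$ with $J/N\arr S(G_L)$ is injective by
Proposition \ref{bloch2}. Thus $J/N\arr S(G_L)$ is injective, and the lemma
follows.
\end{proof}

A map $q$ between $\F_2$-vector spaces is \emph{quadratic} if its polar form
$q(x+y)+q(x)+q(y)$ is bilinear. Such a map vanishes on the span of a set if it
vanishes on the elements of the set and on their pairwise sums.

\begin{lem}\label{quadratic}
A quadratic map $q$ on $W$ which vanishes on the good elements is zero.
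\end{lem}
\begin{proof}
Let $b$ be the polar form of $q$. For $x\in L^\times$ let $r(x)$ be its
polynomial lift of degree less than $d$, and put $\deg x=\deg r(x)$. Denote
the basis of the group ring $\F_2[L^\times]$ by $e_x$ and its augmentation
ideal by $I$, and put $\delta_x=e_x+1$. The linear map
$r:\F_2[L^\times]\arr V$, $e_x\mapsto r(x)$, sends $I^2$ into $W$. We pull $q$
and $b$ back to $I^2$.

\emph{Step 1.} The image of $(e_x+e_y)(e_z+e_u)$ is the class of
\[
\frac{r(xz)\,r(yu)}{r(xu)\,r(yz)},
\]
so $q$ vanishes on it by ($*$). The map $q(\xi\eta)$ is quadratic in each of
$\xi,\eta\in I$. Treating one variable at a time, we get $q(\xi\eta)=0$ for
all $\xi,\eta\in I$. Hence $b(\xi\eta,\xi'\eta)=0$, and so
$b(\xi\eta,\xi'\eta')=b(\xi\eta',\xi'\eta)$. It follows that
\[
f(\xi_1,\xi_2,\xi_3,\xi_4)=b(\xi_1\xi_2,\xi_3\xi_4)
\]
is symmetric in all four variables. A factor $e_x$ can be moved between the
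first two variables, and hence between any two.

\emph{Step 2.} We show that $f=0$. By (\ref{thue}), the ideal $I$ is generated
by the $\delta_y$ with $\deg y\leq d/2$. Let $I'$ be the ideal generated by
the $\delta_x$ with $\deg x<d/2$. For such $x$ and $y$ we have
$r(xy)=r(x)r(y)$, so $\delta_x\delta_y$ has trivial image in $W$. By Step 1,
$f$ therefore vanishes whenever one variable lies in $I'$. Moreover
$\delta_{y/x}=\delta_y+e_{y/x}\delta_x$. So by (\ref{thue}) the space $I/I'$
is spanned by the $\delta_y$ with $\deg y\leq d/2$. If $y_1,\dots,y_4$ have
degree at most $d/2$, then
\[
f(\delta_{y_1},\dots,\delta_{y_4})=
q(\delta_{y_1}\delta_{y_2}+\delta_{y_3}\delta_{y_4})=
q\bigg(\frac{r(y_1)\,r(y_2)\,r(y_3y_4)}{r(y_1y_2)\,r(y_3)\,r(y_4)}\bigg)=0
\]
by ($*$). Thus $f=0$, and $q$ vanishes on $r(I^2)$.

\emph{Step 3.} As in the proof of Lemma \ref{generators}, $W$ is spanned by
$r(I^2)$ and the elements $P'/r(y)$, where $P'<P$ has degree $d$ and residue
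$y$. By ($*$), $q$ vanishes on these elements and on the quotient of any two.
The elements $e_y\delta_u\delta_v$ span $I^2$, and the product of $P'/r(y)$
with $r(e_y\delta_u\delta_v)$ is the class of
\[
\frac{P'\,r(yuv)}{r(yu)\,r(yv)}.
\]
Again $q$ vanishes on it by ($*$). Hence $q=0$.
\end{proof}

\section{Proof of Proposition \ref{syzygy}}\label{proof}

\begin{lem}\label{rigid}
Let $K=F(t)$. If $x\in D(K)$ and $\rho(x)=0$, then $x$ comes from $D(F)$.
\end{lem}
\begin{proof}
We keep the notation of Section \ref{rational}. Let $D_V$ and $D_{V'}$ be the
images of $V^{\otimes3}$ and $V'^{\otimes3}$ in $D(K)$. By induction along the
well-ordering, it suffices to prove that $x\in D_{V'}$ implies $x\in D_V$.

By (D1) and (D2) we can write
\[
x\equiv\lan-P,u,P\ran+\sum_l\lan P,v_l,u_l\ran\pmod{D_V},
\]
with $u,u_l,v_l\in V$ and the $v_l$ linearly independent. Then $\rho(x)$ is
the sum of an element of $\rho(D_V)$ and
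\[
(-P)\otimes\{P,u\}+\sum_l\big(P\otimes\{v_l,u_l\}+v_l\otimes\{P,u_l\}\big).
\]
Apply the tame symbol at $P$ to the second factor. This shows that $u$ and all
$u_l$ lie in $W$. Apply the valuation at $P$ to the first factor. This shows
that
\[
\xi=P\otimes u+\sum_lv_l\otimes u_l\in V'\otimes W
\]
has trivial image in $k_2^M(K)$. Define a linear map
$\phi:V'\otimes W\arr D(K)/D_V$ by
\[
\phi(P\otimes w)=\lan-P,w,P\ran,\qquad
\phi(v\otimes w)=\lan P,v,w\ran\quad(v\in V).
\]
We must prove that $\phi(\xi)=0$.

Let $w$ be good, say $1-w=Pv$. We use (D3) for $a=w$ and for $a=Pv$, and then
(D2). Modulo $D_V$ we obtain
\begin{align*}
0&=\lan-w,Pv,w\ran\equiv\phi((-w)\otimes w),\\
0&=\lan-Pv,w,Pv\ran\equiv\lan-P,w,P\ran+\lan P,w,v\ran+\lan v,w,P\ran\\
&=\lan-P,w,P\ran+\lan P,v,w\ran\equiv\phi((1-w)\otimes w).
\end{align*}
By the first formula and Lemma \ref{quadratic}, $\phi((-w)\otimes w)=0$ for
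all $w\in W$. By the second formula and Lemma \ref{steinberg}, we may assume
that $\xi$ has trivial image in $S(V')$.

By (\ref{polar}) we then have $\xi=(-v)\otimes v+\eta$, where $v\in V'$ and
$\eta$ is a sum of tensors $y\otimes z+z\otimes y$. The image of $\xi$ in the
symmetric algebra of $V'/W$ is zero, and this algebra is a domain. So $v$ or
$-v$ lies in $W$. Interchanging them only changes $\eta$, so we may assume
$v\in W$. Now $\eta$ is symmetric with zero diagonal and lies in
$V'\otimes W$. Hence it is a sum of tensors $w\otimes w'+w'\otimes w$ with
$w,w'\in W$. By (\ref{polar}), $\xi$ is a sum of tensors $(-w)\otimes w$ with
$w\in W$. Thus $\phi(\xi)=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{syzygy}]
For $R=\OO_m$, let $Z(R)$ be the kernel of (\ref{rho}) on $G_R^{\otimes3}$.
The sequence
\[
0\arr Z(R)\arr G_R^{\otimes3}\overset{\rho}{\arr}
G_R\otimes k_2^M(R)\arr k_3^M(R)\arr0
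\]
is exact, since the kernel of the product map is spanned by the elements
$a\otimes\{c,1-a\}=\rho(a\otimes c\otimes(1-a))$. By (\ref{kunneth}) and
Lemma \ref{deform}, $\pi_0Z=0$. So any $z\in Z(F)$ equals $y(1)-y(0)$ with
$y\in Z(\OO_1)$. By Lemma \ref{rigid}, the class of $y$ in $D(F(t))$ comes
from $D(F)$. By Lemma \ref{special}, $y(0)$ and $y(1)$ have the same class in
$D(F)$. Hence $z$ vanishes in $D(F)$.
\end{proof}

\section{Integral Bloch-Wigner exact sequence}

For pairwise commuting elements $g_1,\dots,g_n$ of a group, let
$\cc(g_1,\dots,g_n)$ be the Pontryagin product of their classes. It is
multilinear, alternating and invariant under simultaneous conjugation. For
$a\in\fff$ put
\[
a_1=\diag(a,1),\qquad a_2=\diag(1,a),\qquad \hat a=\diag(a,a^{-1}).
\]
Conjugation by $\mtx0110$ interchanges the subscripts $1$ and $2$ and inverts
$\hat a$. We use this without further mention. Recall that
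\[
\iota:K_2^M(F)\arr H_2(\GL_2),\qquad \{b,c\}\mapsto\cc(b_1,\hat c),
\]
is an isomorphism onto the kernel of $\det_*$
\cite[\S 2]{hutchinson-tao}, \cite[\S 2]{mirzaii2015}. Multiplication by
scalar matrices gives a product $\fff\otimes H_2(\GL_2)\arr H_3(\GL_2)$, which
we denote by $a*\xi$. Define
\begin{align*}
\Phi&:\fff\otimes K_2^M(F)\arr H_3(\GL_2),&
a\otimes\{b,c\}&\mapsto a*\iota\{b,c\}=\cc(aI,b_1,\hat c),\\
\Psi&:(\fff)^{\otimes3}\arr H_3(\GL_2),&
a\otimes b\otimes c&\mapsto\cc(a_1,b_2,\hat c).
\end{align*}
In this section $\rho:(\fff)^{\otimes3}\arr\fff\otimes K_2^M(F)$ is the
integral map given by (\ref{rho}). Expanding $\hat c=c_1c_2^{-1}$ and
$aI=a_1a_2$, we find
\begin{gather}
\Psi(a\otimes b\otimes c)=-\cc(a_1,b_2,c_2)-\cc(b_1,a_2,c_2),\label{psi}\\
\Phi\rho(a\otimes b\otimes c)=\cc(a_2,b_1,\hat c)+\cc(b_2,a_1,\hat c)
=-2\Psi(a\otimes b\otimes c).\label{twice}
\end{gather}
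In view of (\ref{psi}), a theorem of Mirzaii
(\cite[Theorem 3.1]{mirzaii2012}, see also \cite[Theorem 2.1]{mirzaii2015})
states that
\begin{equation}\label{kernel}
\ker\big(H_3(\GL_2)\arr H_3(\GL_3)\big)=\Psi(\ker\rho).
\end{equation}

\begin{lem}\label{phi}
The map $\Phi$ vanishes on ${}_2(\fff\otimes K_2^M(F))$.
\end{lem}
\begin{proof}
For abelian groups $A$ and $B$, the group ${}_2(A\otimes B)$ is generated by
the images of ${}_2A\otimes B$ and $A\otimes{}_2B$. This is clear for cyclic
groups, and follows in general by taking direct sums and direct limits. By
(\ref{torsion}), it therefore suffices to consider $a\otimes\{b,-1\}$ and
$(-1)\otimes\{b,c\}$. Since $\{b,-1\}=\{b,b\}$,
\[
\Phi(a\otimes\{b,-1\})=-\cc(a_1,b_1,b_2)-\cc(a_2,b_1,b_2)=0.
\]
Since $\hat c=c_1^2(cI)^{-1}$ and $(-I)^2=I$,
\[
\Phi((-1)\otimes\{b,c\})=-\cc(-I,b_1,cI)=\Phi(c\otimes\{b,-1\})=0.\qedhere
\]
\end{proof}

\begin{lem}\label{trilog}
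If $a\neq0,1$, then $\Psi((-a)\otimes(1-a)\otimes a)=0$.
\end{lem}
\begin{proof}
Put $\xi=\cc((-a)_1,(1-a)_2)$. Since $\hat a=(-a)_1^2(aI)^{-1}$, the element
in question is $-(a*\xi)$. Let $g=\mtx0a10$ and $\xi'=\cc(g,I-g)$. As
$g^2=aI$,
\[
a*\xi'=\cc(g^2,g,I-g)=0.
\]
We have $\det g=-a$ and $\det(I-g)=1-a$. Hence $\xi'-\xi=\iota(\delta)$ for
some $\delta\in K_2^M(F)$. By Lemma \ref{phi}, it suffices to prove
$2\delta=0$. By the transfer, it suffices to prove that $\xi=\xi'$ over
$F(e)$, where $e^2=a$.

Over this field $g$ is conjugate to an upper triangular matrix with diagonal
$(e,-e)$. The diagonal and the upper triangular groups have the same homology
\cite[Theorem 1.9]{suslin1985}, so $\xi'=\cc(e_1(-e)_2,(1-e)_1(1+e)_2)$. The
definition of $\iota$ gives
\[
\cc(x_1y_2,u_1v_2)=\cc((xy)_1,(uv)_1)-\iota(\{x,v\}+\{y,u\}).
\]
Thus $\xi=\xi'$ follows from
\[
\{e,1+e\}+\{-e,1-e\}=\{-1,1-a\}=\{-a,1-a\}.\qedhere
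\]
\end{proof}

We can now prove our main theorem. Recall that $\Hb_3(\SL_2)$ is the image of
$H_3(\SL_2)$ in $H_3(\GL_2)$.

\begin{thm}\label{main}
Let $F$ be an infinite field.
\par {\rm (i)} The map $H_3(\GL_2(F),\z)\arr H_3(\GL_3(F),\z)$ is injective.
\par {\rm (ii)} The natural maps from $\Hb_3(\SL_2)$ to $K_3(F)^\ind$ and to
$\Ht_3(\SL_2)$ are isomorphisms. In particular there is an exact sequence
\[
0\arr\tors(\mu_F,\mu_F)^\sim\arr\Hb_3(\SL_2(F),\z)\arr B(F)\arr0.
\]
\end{thm}
\begin{proof}
(i) Let $X$ be the group of those $x\in(\fff)^{\otimes3}$ for which
$\rho(x)=2y$ for some $y$. By Lemma \ref{phi}, the formula
\[
\kappa(x)=\Psi(x)+\Phi(y)
\]
defines a homomorphism $\kappa:X\arr H_3(\GL_2)$. It agrees with $\Psi$ on
$\ker\rho$. So by (\ref{kernel}) it suffices to prove $\kappa=0$.

By Proposition \ref{syzygy}, $X$ is generated by $2(\fff)^{\otimes3}$ and the
tensors occurring in (D1), (D2) and (D3). The map $\kappa$ vanishes on
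$2(\fff)^{\otimes3}$ by (\ref{twice}). For (D1) we have
$\rho(a\otimes a\otimes c)=2(a\otimes\{a,c\})$, and
\[
\kappa(a\otimes a\otimes c)=\cc(a_1,a_2,\hat c)+\cc(aI,a_1,\hat c)=0.
\]
The cyclic sum in (D2) lies in $\ker\rho$, because the six terms of its image
cancel in pairs. By (\ref{psi}), the same cancellation shows that $\Psi$ kills
it. The tensor in (D3) lies in $\ker\rho$, and $\Psi$ kills it by
Lemma \ref{trilog}.

(ii) We have $H_3(\GL_3)\simeq H_3(\GL)$ \cite{suslin1985}, and $H_3(\SL)$ is
a retract of $H_3(\GL)$ by means of $g\mapsto\diag(\det(g)^{-1},g)$. So (i)
identifies $\Hb_3(\SL_2)$ with the image of $H_3(\SL_2)$ in $H_3(\SL)$. By
Hutchinson and Tao \cite[\S 3]{hutchinson-tao}, this image is the kernel of
Suslin's map $\varepsilon:H_3(\SL)\arr K_3^M(F)$, and
$\im(\varepsilon)=2K_3^M(F)$.

The Hurewicz map induces $K_3(F)/\{-1\}K_2(F)\simeq H_3(\SL)$
\cite[Corollary 5.2]{suslin1991}. The resulting map $h:K_3^M(F)\arr H_3(\SL)$
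has cokernel $K_3(F)^\ind$ and satisfies $\varepsilon h=\pm2$
\cite[\S 4]{suslin1985}. Hence
\[
\ker(\varepsilon)+\im(h)=H_3(\SL),\qquad
\ker(\varepsilon)\cap\im(h)=h({}_2K_3^M(F))=0,
\]
where the last equality follows from (\ref{torsion}). Therefore
$\Hb_3(\SL_2)\simeq K_3(F)^\ind$, and (\ref{suslin}) gives the exact sequence.

The map $\Hb_3(\SL_2)\arr\Ht_3(\SL_2)$ is surjective by
\cite[Lemma 3.3]{mirzaii2015}. An element $x$ of its kernel has the form
$x'+\sum\cc(a_1,b_2,c_2)$ with $x'\in H_3(\GL_1)$. Applying $\det_*$ gives
$x'=-\sum\cc(a_1,b_1,c_1)$. The retraction above sends $\cc(a_1,b_2,c_2)$ into
$\im(h)$ \cite[proof of Theorem 5.1]{mirzaii-mokari}. Up to sign, it sends
$\cc(a_1,b_1,c_1)$ to
$\cc(\hat a,\hat b,\hat c)=\cc(a_1,\hat b,\hat c)-\cc(a_2,\hat b,\hat c)=0$.
So $x$ vanishes in $K_3(F)^\ind$, and thus $x=0$.
\end{proof}

\begin{cor}\label{sequences}
For every infinite field $F$ there are exact sequences
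\begin{gather*}
0\arr K_3(F)^\ind\arr H_3(\GL_2)/H_3(\GL_1)\arr
\fff\otimes K_2^M(F)\arr k_3^M(F)\arr0,\\
H_2(\fff,H_2(\SL_2))\overset{d^2}{\arr}H_3(\SL_2)_\fff
\overset{\alpha}{\arr}K_3(F)^\ind\arr0.
\end{gather*}
\end{cor}
\begin{proof}
The Lyndon-Hochschild-Serre spectral sequence of the split surjection
$\det:\GL_2\arr\fff$ identifies the cokernel of $d^2$ with $\Hb_3(\SL_2)$. It
also shows that $H_3(\GL_2)/H_3(\GL_1)$ contains this group, with quotient
$H_1(\fff,H_2(\SL_2))$. By \cite[Theorem 3.2]{hutchinson-tao}, this quotient
is the kernel of the product map $\fff\otimes K_2^M(F)\arr k_3^M(F)$. Now
apply Theorem \ref{main}.
\end{proof}

For fields, the next result weakens the hypothesis $\fff=(\fff)^2$ of
\cite[Corollary 5.4(ii)]{mirzaii2011}.

\begin{cor}\label{positive}
If $K_2^M(F)$ and $\mu_F$ are $2$-divisible, then $\alpha$ is an isomorphism.
\end{cor}
\begin{proof}
The surjection $H_2(\SL_2)\arr K_2^M(F)$ has kernel $I^3(F)$, where $I(F)$ is
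the fundamental ideal of the Witt ring \cite{suslin1987},
\cite[\S 2]{hutchinson-tao}. As $k_2^M(F)=0$, we have $I^2(F)=I^3(F)$. Hence
$I^2(F)=\bigcap_nI^n(F)=0$ \cite[\S 6]{ekm}. So $H_2(\SL_2)=K_2^M(F)$, with
trivial action.

The group $H_2(\fff,K_2^M(F))$ is an extension of $\tors(\mu_F,K_2^M(F))$ by
$\bigwedge^2\fff\otimes K_2^M(F)$. Both are $2$-divisible, since the
$2$-primary part of the first is zero or the $2$-primary torsion of
$K_2^M(F)$. The squaring map of $\fff$ acts on them by $2$ and $4$, so it is
surjective on $H_2(\fff,K_2^M(F))$. The multiplication
$\fff\times\SL_2\arr\GL_2$ covers the squaring map, and $d^2$ vanishes for
the direct product. Therefore $d^2=0$.
\end{proof}

\begin{rem}\label{rings}
The isomorphism $\Hb_3(\SL_2)\simeq K_3^\ind$ does not extend to all rings
with many units. Let $F=\F_2(b,c)$, let $R=F[\epsilon]$ be the ring of dual
numbers, and put $a=1+\epsilon$. Then $aI$ is central in $\SL_2(R)$ and
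$\iota\{b,c\}$ comes from $H_2(\SL_2(F))$. So $x=\cc(aI,b_1,\hat c)$ lies in
$\Hb_3(\SL_2(R))$. As $a^2=1$, its stable image is the Hurewicz image of
$\{b,c,a\}$ \cite[Corollary 2.2]{mirzaii-mokari}. Hence $x$ vanishes in
$K_3(R)^\ind$. But $x\neq0$, since its Dennis trace is
$d\log a\otimes(d\log b\wedge d\log c)$, in the K\"unneth summand
$\Omega^1_{\F_2[\epsilon]}\otimes\Omega^2_F$ of the Hochschild homology group
$HH_3(R/\F_2)$. We do not know whether Theorem \ref{main} holds for all rings
with many units in which $2$ is invertible.
\end{rem}

\section{Suslin's question}

Hutchinson used valuations to show that the kernel of
$H_3(\SL_2)\arr K_3(F)^\ind$ is often large \cite{hutchinson-refined},
\cite{hutchinson-q}; see also \cite{hmm}. A uniformizer acts on the quotients
he finds by $-1$, so they disappear from the coinvariants once $2$ is
inverted. Our examples come from the fact that this sign is invisible modulo
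two.

Let $v$ be a discrete valuation of $F$, with valuation ring $\OO$, uniformizer
$\pi$ and residue field $k$. Put $g=\diag(1,\pi)$ and
\[
\Gamma_0=\SL_2(\OO),\qquad\Gamma_1=g\Gamma_0g^{-1},\qquad
\Delta=\Gamma_0\cap\Gamma_1.
\]
The group $\Delta$ is the preimage of the upper triangular subgroup
$\mathcal{B}\se\SL_2(k)$, and $\SL_2=\Gamma_0*_\Delta\Gamma_1$
\cite[II.1.4]{serre}. The matrices $u_1$, $u\in\OO^\times$, normalize
$\Gamma_0$ and $\Gamma_1$. The matrix $\omega=\mtx01\pi0$ interchanges them,
and $\omega^2$ is central. The determinants of these matrices generate $\fff$.

Let $y$ be a $3$-chain of $\Gamma_0$, in the bar complex, whose boundary is a
chain of the diagonal subgroup. Since $g$ commutes with diagonal matrices,
\[
z(y)=y-gyg^{-1}
\]
is a cycle of $\SL_2$.

\begin{prp}\label{valuation}
Suppose that $v$ is trivial on an infinite subfield $F_0$. There is a
homomorphism $\theta:H_3(\SL_2)_\fff\arr\bigwedge^2G_k$ such that
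$\theta(\ker\alpha)$ contains $a\wedge(1-a)$ for all
$a\in F_0\setminus\{0,1\}$.
\end{prp}
\begin{proof}
Let $\chi:\Delta\arr G_k$ be given by the upper left entry. Let $\theta$ be
the composite of the Mayer-Vietoris boundary $H_3(\SL_2)\arr H_2(\Delta)$ with
$\chi_*:H_2(\Delta)\arr\bigwedge^2G_k$. Conjugation by $u_1$ preserves both
maps. Conjugation by $\omega$ changes the sign of the boundary and inverts
$\chi$. Since $G_k$ is killed by $2$, the map $\theta$ factors through the
coinvariants.

Put $b=1-a$. In the universal central extension of $\SL_2(F_0)$, the
commutator of lifts of $\hat a$ and $\hat b$ is $c(a,b)c(b,a)^{-1}$, where $c$
is the Steinberg cocycle. Both factors are trivial since $a+b=1$
\cite[\S 7]{steinberg}. So there is a $3$-chain $y$ of $\SL_2(F_0)$ with
boundary $[\hat a|\hat b]-[\hat b|\hat a]$. Then $\theta(z(y))=a\wedge b$.

Conjugation by $g$ is chain homotopic to the identity on the bar complex of
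$\GL_2$. Applying the standard homotopy to $y$ shows that the class of $z(y)$
in $H_3(\GL_2)$ is $\pm\cc(\pi_2,\hat a,\hat b)$. But
\[
\cc(\pi_2,\hat a,\hat b)=\cc(\pi_2,a_1,\hat b)+\cc(\pi_1,a_1,\hat b)
=\Phi(\pi\otimes\{a,b\})=0.
\]
Hence $\alpha(z(y))=0$.
\end{proof}

\begin{prp}\label{global}
If $F$ is a global field and $\chr(F)\neq2$, then $H_3(\SL_2)_\fff$ is not
finitely generated.
\end{prp}
\begin{proof}
Let $x_1,\dots,x_m\in H_3(\SL_2)$, and let $F^s$ be a separable closure of
$F$. Squares act trivially on the homology of $\SL_2$, so
Corollary \ref{positive} gives $H_3(\SL_2(F^s))\simeq K_3(F^s)^\ind$. This
group is $2$-divisible \cite{suslin1983}, \cite{suslin1984}. So there is a
finite separable extension $E/F$, containing $\sqrt{-1}$, over which all $x_l$
become divisible by $2$. Choose a finite place $v$ of odd residue
characteristic which splits completely in $E$. Then $|k|\equiv1\pmod4$.

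Let $2^n$ be the exact power of $2$ dividing $|k|-1$. The $2$-primary part of
$H_3(\SL_2(k))$ is cyclic of order $2^{n+1}$ \cite[\S 3]{hutchinson-bw}. The
$2$-primary parts of $H_3(\mathcal{B})$ and $H_2(\mathcal{B})$ are those for
the cyclic group $k^\times$, so they have orders $2^n$ and $1$. Hence
\[
\Pi=H_3(\SL_2(k),\mathcal{B})/2
\]
has order two and is generated by the image of $H_3(\SL_2(k))$. Here and below
a pair of groups indicates relative homology. Excision gives a homomorphism
\[
\sigma:H_3(\SL_2)\arr H_3(\SL_2,\Gamma_1)\simeq H_3(\Gamma_0,\Delta)\arr\Pi.
\]
Since $v$ splits, $\sigma$ factors through $H_3(\SL_2(E))$. Thus
$\sigma(x_l)=\sigma(\omega x_l)=0$.

We claim that $\sigma\neq0$. For $R=\OO$ or $k$, let $T(R)\se M(R)$ be the
diagonal and the monomial subgroups of $\SL_2(R)$. Then
$H_3(M(R),T(R))\simeq H_2(M(R),\z^-)$, where $\z^-$ is the sign module of
$M(R)/T(R)=\z/2$. Consider the spectral sequence
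\[
E^2_{p,q}(R)=H_p(\z/2,H_q(T(R))\otimes\z^-)\Rightarrow H_{p+q}(M(R),\z^-).
\]
We have $E^2_{0,2}(k)=0$, $E^2_{1,1}(R)=G_R$ and $E^2_{2,0}(R)=\z/2$. No
differential leaves $E^2_{1,1}$, and $G_\OO\arr G_k$ is surjective. The
differential leaving $E^2_{2,0}(\OO)$ takes values in
$\{\pm1\}\se E^2_{0,1}(\OO)=\OO^\times$, and $\{\pm1\}$ injects into
$k^\times$. So it has the same kernel for $\OO$ and for $k$. It follows that
\[
H_3(M(\OO),T(\OO))\arr H_3(M(k),T(k))
\]
is surjective. The index of $M(k)$ in $\SL_2(k)$ is odd, so the last group
maps onto $\Pi$. Choose a relative cycle $y$ of $(M(\OO),T(\OO))$ with nonzero
image in $\Pi$. This image is $\sigma(z(y))$, which proves the claim.

The map $H_3(\SL_2)\arr\Pi\oplus\Pi$, $x\mapsto(\sigma(x),\sigma(\omega x))$,
is $\fff$-equivariant if units act trivially on the target and $\pi$
interchanges the summands. Its image is a nonzero submodule, so it is the
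diagonal or the whole group. In both cases the image has nonzero coinvariants.
Since all $x_l$ map to zero, they do not generate $H_3(\SL_2)_\fff$.
\end{proof}

\begin{thm}\label{question}
{\rm (i)} Let $F$ be an infinite field which is finitely generated over its
prime field. If $F$ is a global field of characteristic $2$, then $\alpha$ is
an isomorphism. Otherwise $\ker(\alpha)$ is infinite.
\par {\rm (ii)} Let $F$ be finitely generated over an algebraically closed
field. If the transcendence degree is at most one, then $\alpha$ is an
isomorphism. Otherwise $\ker(\alpha)$ is infinite.
\end{thm}
\begin{proof}
In the two positive cases $K_2^M(F)$ is $2$-divisible
\cite[Chapter I, \S 5]{bass-tate}, and so is $\mu_F$. Thus
Corollary \ref{positive} applies. For a global field, $K_3(F)^\ind$ is
finitely generated \cite{merkurjev-suslin}. So Proposition \ref{global}
settles the other global fields.

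In the remaining cases $F$ is a finite separable extension of $F_0(t)$, where
$F_0$ is $\q$ or a rational function field $F_1(u)$. Choose a place $t=e$,
with $e\in F_0$, which is unramified in $F$, and a valuation $v$ above it. Its
residue field $k$ is finite and separable over $F_0$. By
Proposition \ref{valuation}, it suffices to show that the elements
$a\wedge(1-a)$, $a\in F_0\setminus\{0,1\}$, span an infinite subspace of
$\bigwedge^2G_k$.

Take infinitely many primes of $\z$ or of $F_1[u]$ which are unramified in
$k$, and a valuation of $k$ above each. Given a finite subspace of
$\bigwedge^2G_k$, we can find two of these valuations $v_1\neq v_2$ such that
$v_1\wedge v_2:\bigwedge^2G_k\arr\F_2$ vanishes on it. By approximation there
is $a\in F_0$ with $v_1(a)=v_2(1-a)=1$. Then $v_1\wedge v_2$ does not vanish
on $a\wedge(1-a)$, so this element lies outside the given subspace.
\end{proof}

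\end{document}
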